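\documentclass[3p]{elsarticle}
\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{tabularx}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newproof{pf}{Proof}

\newcommand{\probdef}[1]{\begin{center}\noindent\fbox{\parbox{0.75\linewidth}{#1}}\end{center}}
\newcommand{\opt}{\textup{opt}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\begin{frontmatter}
\title{Approximating the maximum balanced biclique is W[1]-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, unless $\textup{FPT}=\textup{W[1]}$, no fixed-parameter tractable algorithm approximates the largest balanced biclique of a graph within a constant factor, or even within a factor $k^{o(1)}$, where $k$ is the size of the biclique. Earlier lower bounds for this task assumed either a gap or average-case hardness. The reduction is deterministic, and it gives the same bound for induced matchings in bipartite graphs.
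\end{abstract}

\begin{keyword}
inapproximability \sep fixed-parameter tractability \sep biclique \sep Reed-Solomon codes \sep threshold graphs
\end{keyword}
\end{frontmatter}

\section{Introduction}

Whether a W[1]-hard problem becomes easier when we settle for an approximate solution is by now a central question of parameterized complexity; see the survey \cite{survey}. An algorithm runs in {\em fpt-time} if it takes $f(k)\cdot n^{O(1)}$ steps, where $n$ is the input size, $k$ is the parameter, and $f$ is computable. For a maximization problem, the usual parameter is the value of the solution we are looking for. An {\em fpt approximation algorithm with ratio $\rho$} has to find, in fpt-time, a solution of value at least $k/\rho(k)$ whenever the optimum is at least $k$. One would like to rule out such algorithms under the standard hypothesis $\textup{FPT}\neq\textup{W[1]}$. As this hypothesis is only about exact solutions, the reduction has to create the gap by itself.

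Two early reductions of this kind are due to Marx \cite{marx}, who used perfect hashing and Reed-Solomon codes to show that weighted monotone and antimonotone circuit satisfiability admit no ratio at all. Results for graph problems came later. Karthik, Laekhanukit and Manurangsi \cite{klm} excluded every ratio $\rho(k)$ for \textsc{Dominating Set}; see \cite{gr,lz} for recent improvements. Lin \cite{lin-clique} excluded every constant ratio for \textsc{Clique}. Karthik and Khot \cite{kk} extended this to $k^{o(1)}$, and Chen et al.~\cite{cfll} gave a simpler proof.

Much less is known about \textsc{Maximum Balanced Biclique}, where we look for the largest $k$ such that a given bipartite graph contains $K_{k,k}$. Even the W[1]-hardness of the exact problem was a long-standing question until Lin \cite{lin-biclique} proved it. His reduction, like that of Bukh, Karthik and Narayanan \cite{bkn}, has a large gap on {\em one} side: the number of common neighbors of $k$ vertices is hard to approximate. It does not produce a constant-factor gap on both sides at once. Chalermsook et al.~\cite{cck} ruled out every ratio $o(k)$ under Gap-ETH, and Manurangsi, Rubinstein and Schramm \cite{mrs} did so under a strong form of the planted clique hypothesis. Recent applications still rest on the Gap-ETH bound \cite{ladder}, although a preprint \cite{eth} (which we do not use) has since announced that ETH, and with it Gap-ETH, is false. To our knowledge, no constant ratio greater than 1 has been excluded under $\textup{FPT}\neq\textup{W[1]}$.

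We settle this question by excluding every constant ratio, and in fact every ratio $k^{o(1)}$ (Theorem~\ref{th:main}). The same bound follows for \textsc{Maximum Induced Matching} in bipartite graphs (Corollary~\ref{cor:matching}). Our theorem contains the bound of \cite{kk} for \textsc{Clique}. Indeed, given a bipartite graph, form a graph on its edges in which two edges are adjacent if they are disjoint and span a $K_{2,2}$; the cliques of this graph correspond to balanced bicliques. In the other direction there is a basic obstacle. Reductions to \textsc{Clique} have a group of vertices for each position of an encoding, and they make each group an independent set. A biclique has no constraints inside a side, so nothing prevents it from taking all of its vertices from a few groups.

Our starting point is the idea behind the antimonotone result of \cite{marx}. The $k$ vertices of a clique are written as the rows of a table, each encoded by a Reed-Solomon code. A solution that gets enough {\em columns} right determines the clique, whatever it does in the other columns. We use a table with $r$ columns, where $r$ is much larger than $k$, and a vertex of our graph holds a small piece of every column. The size of a biclique is then bounded by a product over the columns. Getting one column wrong costs only a factor slightly greater than 1, but getting a noticeable fraction of them wrong costs a factor exponential in $r$. Erasure correction takes care of the few wrong columns that an approximate solution can afford.

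The other ingredients have the following origins. Limiting the number of objects that a biclique can use by a threshold graph, and then counting pairs of these objects, is the method of Lin \cite{lin-biclique}. Defining such a graph by random polynomials goes back to Bukh \cite{bukh} and was used for hardness of approximation in \cite{bkn}. Inside a column we use the Hadamard code and decode from differences, as in \cite{lin-clique,kk,cfll}. Processing the coordinates of encoded values in parallel is also central to \cite{pih}. What is new, apart from the way these are combined, is a threshold graph that is nearly exact on {\em both} sides simultaneously (Section~\ref{sec:threshold}). We derandomize it by quantifier elimination over finite fields.

We do not reach the ratio $o(k)$. By the reduction above, that would also settle the corresponding question for \textsc{Clique}, which is raised in \cite{kk,cfll}. Finally, note that a polynomial-time algorithm is in particular an fpt-algorithm, so our result also excludes polynomial-time approximation with ratio $\textup{OPT}^{o(1)}$.

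\section{Preliminaries}\label{sec:prelim}

\textbf{Parameterized approximation.} We write $[n]$ for $\{1,\dots,n\}$. A {\em biclique} in a bipartite graph is a pair $(X,Y)$, where $X$ is a set of left vertices, $Y$ is a set of right vertices, and every vertex of $X$ is adjacent to every vertex of $Y$. We study the following problem.

\probdef{
\textsc{Maximum Balanced Biclique}

\begin{tabularx}{\linewidth}{rX}
{\em Input:} & A bipartite graph $B$ with at least one edge\\
{\em Solutions:} & All bicliques $(X,Y)$ of $B$ with $|X|=|Y|\ge 1$\\
{\em Cost:} & $|X|$\\
{\em Goal:} & max
\end{tabularx}}

Our lower bound applies to the decision version of approximation introduced by Chen, Grohe and Gr\"uber \cite{cgg}, and therefore also to algorithms that output a solution.

\begin{definition}\label{def:cost}
Let $\rho:\mathbb N\to\mathbb Q_{\ge1}$ be computable, with $k/\rho(k)$ nondecreasing and unbounded. An {\em fpt cost approximation algorithm with ratio $\rho$} for a maximization problem receives an instance $x$ and an integer $k$, runs in time $f(k)\cdot|x|^{O(1)}$ for a computable $f$, rejects if $k>\opt(x)$, and accepts if $k\le \opt(x)/\rho(\opt(x))$.
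\end{definition}

We reduce from \textsc{Multicolored Clique}. Here the vertex set of a graph $G$ is partitioned into $V_1,\dots,V_k$, and we ask for a clique with one vertex in each part. This problem is W[1]-hard with parameter $k$ \cite{fhrv}. Throughout, $f$ denotes a computable function that may change from one occurrence to the next, and the constants hidden in $O(\cdot)$ are absolute.

\medskip
\textbf{Product spaces.} Two large subsets of a product space are close in Hamming distance. We need the following instance of this standard fact.

\begin{proposition}\label{prop:close}
Let $\Omega$ be a finite set, and let $P,P'\subseteq\Omega^r$ both have size at least $e^{-r/128}|\Omega|^r$. Then some element of $P$ and some element of $P'$ differ in at most $r/8$ coordinates.
\end{proposition}
\begin{pf}
Let $D$ be the Hamming distance from a uniformly random point to $P$. By McDiarmid's inequality \cite{mcdiarmid}, each of the events $D\le \E D-s$ and $D\ge \E D+s$ has probability at most $e^{-2s^2/r}$ for $s\ge0$. Since $D=0$ on $P$, the first bound gives $\E D\le r/16$. The second shows that $D\le \E D+r/16$ at some point of $P'$.
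\qed\end{pf}

\textbf{Finite fields.} By a {\em formula} we mean a first-order formula in the language of rings. The next two results are needed only to make the reduction deterministic.

\begin{thm}[Ax \cite{ax}, Kiefe \cite{kiefe}; see also \cite{cdm}]\label{th:ax}
\leavevmode
\begin{enumerate}
\item[(a)] It is decidable whether a given sentence is true in every finite field.
\item[(b)] For every formula $\varphi(x_1,\dots,x_m)$ there is a formula $\psi(x_1,\dots,x_m)$ that is equivalent to $\varphi$ in all sufficiently large finite fields and is a Boolean combination of formulas $\exists y\,(p(x_1,\dots,x_m,y)=0)$, where $p$ is an integer polynomial and $y$ is a single variable.
\end{enumerate}
\end{thm}

\begin{proposition}\label{prop:find}
Given a formula $\varphi(x_1,\dots,x_m)$ and a field $F$ with $q$ elements in which $\varphi$ has a solution, a solution can be found deterministically in time $f(|\varphi|)\cdot q^{O(1)}$.
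\end{proposition}
\begin{pf}
We first show how to evaluate a formula $\theta$ at a given point. Enumerate the pairs $(\psi,q_1)$, with $\psi$ of the form described in (b). Use (a) to test the sentence saying that $\theta$ and $\psi$ are equivalent if the field has at least $q_1$ elements. By (b), the search stops, after a time that depends only on $\theta$. If $q<q_1$, we evaluate $\theta$ by brute force. Otherwise, we evaluate $\psi$ by trying all $q$ values for each quantifier separately.

Now fix $x_1,\dots,x_m$ one after the other. In step $i$, try all $q$ values of $x_i$, and keep one for which $\exists x_{i+1}\dots\exists x_m\,\varphi$ is true.
\qed\end{pf}

\section{Threshold graphs}\label{sec:threshold}

Let $H\ge1$ and $w\ge 202$ be integers, let $T:=2wH$, and let $F$ be a field with $q$ elements. We use two kinds of {\em items}:
\begin{itemize}
\item a {\em pin} consists of one of $T$ {\em pin sorts} and a {\em tag} in $F^{T+1}$;
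\item an {\em atom} consists of one of $H$ {\em atom sorts}, a {\em label} in $F^T$, and a tag in $F^{T+1}$.
\end{itemize}
An {\em item graph} is a bipartite graph in which each side is a copy of the set of all items. A biclique in an item graph has {\em profile} $(\alpha,\beta,\alpha',\beta')$ if it contains $\alpha T$ pins and $\beta H$ atoms on the left, and $\alpha'T$ pins and $\beta'H$ atoms on the right.

The labels will carry the encoding of a clique. We want every list of labels to appear in a biclique of profile $(1,1,1,1)$, while no biclique is noticeably larger. The difficulty is that an arbitrary biclique may choose its labels freely, and this extra freedom could increase its size by a constant factor. The pins are there to remove this advantage: they have no labels, and they greatly outnumber the atoms.

\begin{lemma}\label{lem:threshold}
There is a computable function $q_0(H,w)$ such that, if $q\ge q_0(H,w)$, then a family of $HT+1$ item graphs with the following properties can be constructed deterministically in time $f(H,w)\cdot q^{O(T)}$.
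\begin{enumerate}
\item[(T1)] Suppose that a label is prescribed for every atom sort. Then some graph of the family has a biclique that contains exactly one item of every sort on each side, and in which all atoms have the prescribed labels.
\item[(T2)] Suppose that a graph of the family has a biclique of profile $(\alpha,\beta,\alpha',\beta')$ with $\alpha\beta\ge1-1/w$ and $\alpha'\beta'\ge 1-1/w$. Then $\alpha+\beta\le 2+202/w$ and $\alpha'+\beta'\le 2+202/w$.
\end{enumerate}
\end{lemma}
\begin{pf}
We first define a random item graph. For every left sort and every right sort, choose independent, uniformly random polynomials over $F$ of total degree at most $64T^2$. Their variables are the field coordinates of a left item and a right item of these sorts. We choose one polynomial if both sorts are pin sorts, $w$ polynomials if exactly one of them is, and $4w$ polynomials if neither is. Two items are adjacent if all the polynomials belonging to their sorts vanish on them.

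By interpolation, such a polynomial takes independent uniform values at any $64T^2$ distinct points. Hence, if $a,a'\le 8T$ and $b,b'\le 8H$, then any given $a$ pins and $b$ atoms on the left and $a'$ pins and $b'$ atoms on the right form a biclique with probability $q^{-d(a,b,a',b')}$, where
\[
d(a,b,a',b'):=aa'+w(ab'+a'b)+4w\,bb'.
\]
Below, $C$ is a sufficiently large number computable from $H$ and $w$.

\smallskip
{\em Large bicliques are unlikely.} There are at most $q^{(T+1)(a+a')+(2T+1)(b+b')}$ ways to choose the items once their sorts are fixed, and the number of ways to fix the sorts does not depend on $q$. By the union bound, the following holds with probability at least $1-C/q$:
\begin{enumerate}
\item[(T2$'$)] Every biclique with $a,a'\le 8T$ and $b,b'\le 8H$ satisfies
\[
d(a,b,a',b')\le (T+1)(a+a')+(2T+1)(b+b').
\]
\end{enumerate}

{\em The required bicliques are likely.} Prescribe the labels. A {\em choice} assigns a tag to each of the $T+H$ left sorts and each of the $T+H$ right sorts, and thereby selects one item of every sort on each side. Let $Z$ be the number of choices that give a biclique.

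Suppose that two choices agree exactly on a set $S$ of sorts, consisting of $a$ pin sorts and $b$ atom sorts on the left and $a'$ pin sorts and $b'$ atom sorts on the right. They evaluate a polynomial at the same point if and only if both of its sorts belong to $S$. Thus the probability that both give bicliques is $q^{d(a,b,a',b')}$ times the product of the two individual probabilities. Since $a,a'\le T$, $b,b'\le H$, and $wH=T/2$, we have
\[
d(a,b,a',b')\le \tfrac T2(a+a')+wH(a+a')+2wH(b+b')=T|S|.
\]
At most a $q^{-(T+1)|S|}$ fraction of all pairs of choices agree on $S$. Chebyshev's inequality therefore gives
\[
\Pr[Z=0]\le \frac{\E[Z^2]}{(\E Z)^2}-1\le\sum_{S\neq\emptyset}q^{-|S|}\le \frac Cq.
\]

{\em Finding the family.} Take $N:=HT+1$ independent random item graphs. There are $q^{HT}$ ways to prescribe the labels, so (T1) fails with probability at most $q^{HT}(C/q)^N=C^N/q$. The probability that one of the graphs violates (T2$'$) is at most $NC/q$. Hence, for $q\ge q_0:=C^N+NC+1$, there are coefficients for which (T1) holds and every graph satisfies (T2$'$).

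The number of coefficients and the number of items mentioned in (T1) and (T2$'$) are bounded in terms of $H$ and $w$. So these two properties are expressed by a formula that is computable from $H$ and $w$ and whose free variables are the coefficients. We find suitable coefficients by Proposition~\ref{prop:find}, and then list the edges in time $f(H,w)\cdot q^{O(T)}$.

\smallskip
{\em Property (T2$'$) implies (T2).} Divide the inequality in (T2$'$) by $T^2$, and use $H=T/(2w)$ and $T\ge w$. We see that every profile with entries at most 8 satisfies
\begin{equation}\label{eq:profile}
\alpha\alpha'+\frac{\alpha\beta'+\alpha'\beta}{2}+\frac{\beta\beta'}{w}\le\Bigl(1+\frac1w\Bigr)(\alpha+\alpha')+\frac{3(\beta+\beta')}{2w}.
\end{equation}
Consider a biclique as in (T2). Delete items so that every entry of its profile that exceeds 8 becomes 8, and let $(\alpha_0,\beta_0,\alpha_0',\beta_0')$ be the new profile. We apply \eqref{eq:profile} three times.

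First, keep only the atoms. We get $\beta_0\beta_0'\le\frac32(\beta_0+\beta_0')$, so one of $\beta_0$ and $\beta_0'$ is at most 3. By symmetry, assume that $\beta_0\le3$. Then $\beta=\beta_0$, and $\alpha\beta\ge1-1/w$ implies $\alpha_0\ge 1/4$.

Second, keep only the left pins and the right atoms. After division by $\alpha_0$, we get
\[
\beta_0'/2\le 1+1/w+6\beta_0'/w\le 1+49/w.
\]
Thus $\beta'=\beta_0'\le 3$, and consequently $\alpha_0'\ge1/4$.

Third, keep everything, and put $u:=(\alpha_0+\beta)/2$ and $u':=(\alpha_0'+\beta')/2$. We have $u'\ge 1-1/w$: this is clear if $\alpha_0'=8$, and otherwise $u'\ge\sqrt{\alpha'\beta'}$. In the same way, $u\ge1-1/w$. The first two terms of \eqref{eq:profile} add up to $\alpha_0u'+\alpha_0'u$, and the last term is at most $9/w$. Therefore
\[
\alpha_0'\Bigl(u-1-\frac1w\Bigr)\le\frac9w+\alpha_0\Bigl(1+\frac1w-u'\Bigr)\le\frac{25}{w},
\]
which gives $u\le 1+101/w$. In particular $\alpha_0\le 3$, so $\alpha=\alpha_0$ and $\alpha+\beta\le 2+202/w$. Exchanging the sides in this last step gives the bound on $\alpha'+\beta'$.
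\qed\end{pf}

\section{Bicliques}\label{sec:biclique}

We can now prove the main result.

\begin{thm}\label{th:main}
Let $\rho$ be as in Definition~\ref{def:cost}, with $\rho(k)=k^{o(1)}$. If \textsc{Maximum Balanced Biclique} has an fpt cost approximation algorithm with ratio $\rho$, then $\textup{FPT}=\textup{W[1]}$.
\end{thm}
\begin{pf}
Let $\mathbb A$ be such an algorithm, and let $G$ be an instance of \textsc{Multicolored Clique} with $n$ vertices and parts $V_1,\dots,V_k$, where $k\ge2$. For a positive integer $g$, set
\[
M:=2^k,\qquad w:=2^{18}M^3,\qquad t:=2wM,\qquad r:=wg,\qquad K:=\bigl(t^2M(M-1)\bigr)^r.
\]
For fixed $k$, the number $2^g$ is a fixed positive power of $K$. As $\rho(K)=K^{o(1)}$, we can compute from $k$ a value of $g$ with $\rho(K)\le 2^{g-1}$. We fix this $g$ and let $K':=K/2^g$, which is an integer.

Put $H:=rM$ and $T:=2wH=rt$. Let $q$ be the smallest power of 2 with $q\ge\max\{q_0(H,w),r\}$ and $q^{rT/2}\ge n$, and let $F$ be the field with $q$ elements. Note that $q^{rT}\le f(k)\cdot n^2$.

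\smallskip
{\em The table.} We assign distinct $T$-tuples of univariate polynomials over $F$ of degree less than $r/2$ to the vertices of $G$. Fix $r$ distinct elements of $F$. For $j\in[r]$, let $RS(v)[j]\in F^T$ be the value of the tuple of $v$ at the $j$-th of these elements. This is a Reed-Solomon encoding, and it has the usual erasure property:
\begin{equation}\label{eq:rs}
\text{if $RS(v)[j]=RS(v')[j]$ for at least $r/2$ values of $j$, then $v=v'$.}
\end{equation}
As in \cite{marx}, we picture a clique $v_1,\dots,v_k$ as the $k\times r$ table whose $i$-th row is $RS(v_i)$, and we call the elements of $[r]$ {\em columns}. Since $F$ has characteristic 2, the set $F^T$ is a vector space over $\mathbb F_2$. Column $j$ of the table will be represented by the $\mathbb F_2$-linear map $\mathbb F_2^k\to F^T$ that sends the unit vector $\ee_i$ to $RS(v_i)[j]$.

We identify the pin sorts with $[r]\times[t]$ and the atom sorts with $[r]\times\mathbb F_2^k$. Thus every item belongs to a column, and an atom of sort $(j,c)$ also has a {\em class} $c\in\mathbb F_2^k$. A map $L:\mathbb F_2^k\to F^T$ {\em fits} an atom of class $c$ if $L(c)$ is the label of the atom.

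\smallskip
{\em The graph.} For each graph $\Gamma$ in the family of Lemma~\ref{lem:threshold}, we define a bipartite graph $B_\Gamma$. A left vertex of $B_\Gamma$ specifies, for every column $j$,
\begin{itemize}
\item an ordered pair of left pins of column $j$ (possibly equal), and
\item an ordered pair of left atoms of column $j$ with different classes.
\end{itemize}
Right vertices are built from right items in the same way. A left vertex $x$ and a right vertex $y$ are adjacent if the following two conditions hold.
\begin{enumerate}
\item[(E1)] Every item of $x$ is adjacent in $\Gamma$ to every item of $y$.
\item[(E2)] For all $1\le i<i'\le k$, there are adjacent vertices $v\in V_i$ and $v'\in V_{i'}$ of $G$ with the following property. For every column $j$, some $\mathbb F_2$-linear map $L$ fits the four atoms of $x$ and $y$ in column $j$ and satisfies $L(\ee_i)=RS(v)[j]$ and $L(\ee_{i'})=RS(v')[j]$.
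\end{enumerate}
Let $B$ be the disjoint union of the graphs $B_\Gamma$. A vertex of $B$ consists of $4r$ items, so $B$ has $f(k)\cdot q^{O(rT)}=f(k)\cdot n^{O(1)}$ vertices. Condition (E2) can be checked by going through the edges of $G$ and solving systems of linear equations. Hence $B$ can be constructed in time $f(k)\cdot n^{O(1)}$.

The reduction has the following two properties:
\begin{enumerate}
\item[(1)] if $G$ has a multicolored clique, then $B$ has a biclique with $K$ vertices on each side;
\item[(2)] if $B$ has a biclique with at least $K'$ vertices on each side, then $G$ has a multicolored clique.
\end{enumerate}
These imply the theorem. If $B$ has no edges, we reject; otherwise, we run $\mathbb A$ on $(B,K')$. If $G$ has a multicolored clique, then $\opt(B)/\rho(\opt(B))\ge K/\rho(K)\ge K'$, so $\mathbb A$ accepts. If it has none, then $\opt(B)<K'$, so $\mathbb A$ rejects. Since $K'$ is computable from $k$, this solves \textsc{Multicolored Clique} in fpt-time.

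\smallskip
{\em Proof of (1).} Let $v_1,\dots,v_k$ be a clique with $v_i\in V_i$, and define $L_j(c):=\sum_{i=1}^k c_i\,RS(v_i)[j]$. Prescribe the label $L_j(c)$ for the atom sort $(j,c)$, and take the graph $\Gamma$ and the biclique provided by (T1). On each side, this biclique has $t$ pins and $M$ atoms in every column, and the $M$ atoms have different classes. So exactly $K$ left vertices and $K$ right vertices of $B_\Gamma$ are built from its items. Any such left vertex and right vertex satisfy (E1). They also satisfy (E2), with $v=v_i$, $v'=v_{i'}$, and $L=L_j$.

\smallskip
{\em Proof of (2).} Let $(X,Y)$ be a biclique with $|X|,|Y|\ge K'\ge Ke^{-r/w}$. It lies in a single $B_\Gamma$. By (E1), the items occurring in $X$ and the items occurring in $Y$ form a biclique of $\Gamma$; let $(\alpha,\beta,\alpha',\beta')$ be its profile. We proceed in four steps. The first three are stated for $X$ and apply equally to $Y$.

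\smallskip
{\em Step 1: few items are used.} Let $a_j$, $b_j$, and $m_j$ be the number of distinct pins, atoms, and ordered pairs of atoms that the vertices of $X$ specify in column $j$. Thus $\sum_j a_j/t=\alpha r$ and $\sum_j b_j/M=\beta r$. Clearly,
\[
|X|\le \Pi:=\prod_{j=1}^r a_j^2\,m_j .
\]
The two atoms of a pair have different classes, and there are $M$ classes. By the Cauchy-Schwarz inequality, $m_j\le b_j^2(1-1/M)$, that is,
\begin{equation}\label{eq:turan}
\frac{m_j}{M(M-1)}\le\Bigl(\frac{b_j}{M}\Bigr)^2 .
\end{equation}
The inequality of arithmetic and geometric means now gives $e^{-r/w}\le\Pi/K\le(\alpha\beta)^{2r}$. Hence $\alpha\beta\ge1-1/w$, and likewise $\alpha'\beta'\ge1-1/w$. By (T2),
\begin{equation}\label{eq:budget}
\alpha+\beta\le 2+202/w .
\end{equation}

{\em Step 2: almost all columns are exact.} Call column $j$ {\em exact for $X$} if $b_j=M$ and $m_j=M(M-1)$. In an exact column, every ordered pair of distinct atoms is specified by some vertex of $X$. In particular, there is precisely one atom of each class. We claim that a column that is not exact satisfies
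\begin{equation}\label{eq:loss}
\frac{m_j}{M(M-1)}\le\exp\Bigl(2\Bigl(\frac{b_j}{M}-1\Bigr)-\frac1{2M^2}\Bigr).
\end{equation}
If $b_j=M$, then $m_j\le M(M-1)-1$, so the left side is at most $1-1/M^2$. If $b_j\ne M$, then $s:=b_j/M$ satisfies $|s-1|\ge1/M$, and hence
\[
s-1-\ln s\ge \frac1M-\ln\Bigl(1+\frac1M\Bigr)\ge\frac1{3M^2}.
\]
In this case \eqref{eq:loss} follows from \eqref{eq:turan}.

Let $z$ be the number of columns that are not exact for $X$. Multiplying over all columns, and using $a_j/t\le e^{a_j/t-1}$ together with \eqref{eq:budget} and \eqref{eq:loss}, we obtain
\begin{equation}\label{eq:product}
e^{-r/w}\le\frac{\Pi}{K}\le\exp\Bigl(2r(\alpha+\beta-2)-\frac z{2M^2}\Bigr)\le\exp\Bigl(\frac{404r}{w}-\frac z{2M^2}\Bigr).
\end{equation}
Consequently,
\begin{equation}\label{eq:z}
z\le \frac{810M^2r}{w}\le\frac{r}{320M}\le\frac r{16}.
\end{equation}

{\em Step 3: many patterns occur.} Let $\Omega$ be the set of ordered pairs of different classes, so $|\Omega|=M(M-1)$. The {\em pattern} of a vertex is the element of $\Omega^r$ that lists the classes of its two atoms in each column. Let $P_X$ be the set of patterns of the vertices of $X$. In an exact column, the pattern determines which of the $m_j=|\Omega|$ pairs of atoms is specified. Thus at most $\Pi/|\Omega|^{r-z}$ vertices of $X$ have the same pattern. By \eqref{eq:product}, \eqref{eq:z}, and $\ln|\Omega|\le 2M$,
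\[
\frac{|P_X|}{|\Omega|^r}\ge\frac{|X|}{\Pi}\,|\Omega|^{-z}\ge\exp\Bigl(-\frac{405r}{w}-\frac r{160}\Bigr)\ge e^{-r/128}.
\]

{\em Step 4: decoding.} Let $J$ be the set of columns that are exact for both $X$ and $Y$. By \eqref{eq:z}, $|J|\ge 7r/8$. For $j\in J$, let $\Phi_j(c)$ and $\Psi_j(c)$ be the labels of the unique atoms of sort $(j,c)$ occurring in $X$ and in $Y$, respectively.

All pairs of these atoms are specified, and every vertex of $X$ is adjacent to every vertex of $Y$. So by (E2), any two left atoms and any two right atoms occurring in column $j$ are fitted by a common linear map. Taking a left atom and a right atom of the same class shows that $\Phi_j=\Psi_j$, and taking class 0 shows that $\Phi_j(0)=0$. Taking left atoms of classes $c\ne c'$ and the right atom of class $c+c'$ shows that $\Phi_j(c)+\Phi_j(c')=\Phi_j(c+c')$. Hence $\Phi_j$ is linear.

Say that a vertex $v$ of $G$ {\em matches row $i$} if $RS(v)[j]=\Phi_j(\ee_i)$ for at least $3r/4$ columns $j\in J$. Two vertices matching the same row agree in at least $r/2$ columns. By \eqref{eq:rs}, each row is therefore matched by at most one vertex. It remains to show that for all $i<i'$, rows $i$ and $i'$ are matched by adjacent vertices $v\in V_i$ and $v'\in V_{i'}$. The $k$ vertices matching the $k$ rows then form a multicolored clique.

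Fix $i<i'$, and define $\pi:\Omega\to\Omega$ by
\[
\pi(c,c'):=\begin{cases}
(c+\ee_i,\ c'+\ee_{i'}) & \text{if $c+c'\neq \ee_i+\ee_{i'}$,}\\
(c+\ee_i,\ c'+\ee_{i}) & \text{if $c+c'=\ee_i+\ee_{i'}$.}
\end{cases}
\]
In the first case, the sum of the two new classes is neither $0$ nor $\ee_i+\ee_{i'}$. In the second case, the sum does not change. Thus $\pi$ is a well-defined involution of $\Omega$. In both cases, the span of the four classes in $(c,c')$ and $\pi(c,c')$ contains $\ee_i$ and $\ee_{i'}$.

Applying $\pi$ in every column does not change the size of $P_X$. By Step~3 and Proposition~\ref{prop:close}, there are $x\in X$ and $y\in Y$ such that, in all but $r/8$ columns, the pattern of $y$ is the image under $\pi$ of the pattern of $x$. At least $3r/4$ of these columns belong to $J$; let $j$ be any of them. Let $v\in V_i$ and $v'\in V_{i'}$ be the adjacent vertices that (E2) provides for $x$ and $y$. They do not depend on $j$. The map $L$ that (E2) provides for column $j$ agrees with $\Phi_j$ on the classes of the four atoms. Both maps are linear, so they also agree on $\ee_i$ and $\ee_{i'}$. This means that
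\[
RS(v)[j]=\Phi_j(\ee_i)\qquad\text{and}\qquad RS(v')[j]=\Phi_j(\ee_{i'}).
\]
Thus $v$ matches row $i$ and $v'$ matches row $i'$, which proves (2).
\qed\end{pf}

A small change to the graph gives a second lower bound. In \textsc{Maximum Induced Matching}, the goal is to find as many disjoint edges as possible such that no other edge joins two of their endpoints. For bipartite graphs, fpt-inapproximability was proved under Gap-ETH in \cite{cck}.

\begin{corollary}\label{cor:matching}
Let $\rho$ be as in Theorem~\ref{th:main}. If \textsc{Maximum Induced Matching} on bipartite graphs has an fpt cost approximation algorithm with ratio $\rho$, then $\textup{FPT}=\textup{W[1]}$.
\end{corollary}
\begin{pf}
Take the graph $B$ from the previous proof, and let the {\em type} of a vertex be the list of the sorts of its $4r$ items. There are $K$ types, and the biclique constructed in the proof of (1) has exactly one vertex of every type on each side. Define a bipartite graph $B^*$ with the same two sides: a left vertex and a right vertex are adjacent in $B^*$ if they have the same type or are nonadjacent in $B$.

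If $G$ has a multicolored clique, then the biclique of (1) induces a matching with $K$ edges in $B^*$. Conversely, suppose that $B^*$ has an induced matching with $2K'$ edges. The left endpoints of $K'$ of these edges and the right endpoints of the other $K'$ form a biclique of $B$, so $G$ has a multicolored clique by (2). We chose $g$ so that $2K'\le K/\rho(K)$. Hence the cost approximation algorithm, run on $(B^*,2K')$, decides \textsc{Multicolored Clique} in fpt-time.
\qed\end{pf}

\end{document}
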